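\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Zilber--Pink for curves with totally real asymptotes]%
{The Zilber--Pink conjecture for curves in $Y(1)^n$ \\
with totally real asymptotes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Zilber--Pink conjecture for curves in $Y(1)^n$ which have a
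suitable totally real asymptote parallel to each coordinate axis, with one
exception allowed. The main step is to bound the height of a point
satisfying two modular relations by a constant times the square of its degree.
\end{abstract}

\maketitle

\section*{Introduction}

Let $Y(1)$ be the $j$-line. The Zilber--Pink conjecture predicts that a curve
in $Y(1)^n$ which lies in no proper special subvariety has only finitely many
points on special subvarieties of codimension at least two. The method of
Habegger and Pila \cite{HP12} reduces this to an upper bound for the height of
a point at which two pairs of coordinates are isogenous. To our knowledge, the
conjecture is open for every $n \geq 4$, the remaining difficulty being two
\emph{disjoint} pairs. We prove the required bound for a new class of curves.

Let $C \subseteq Y(1)^n$ be a geometrically irreducible curve over a number
field $k$, let $X$ be its smooth projective model, and let
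$j_1, \ldots, j_n \in k(X)$ be the coordinate functions. We write $\Phi_N$ for
the $N$-th modular polynomial. We call $C$ \emph{free} if no $j_m$ is constant
and no $\Phi_N(j_l, j_m)$ with $l \neq m$ vanishes identically. An
\emph{asymptote in the direction $i$} is a point $s$ of $X$ which is a pole of
$j_i$ and of no other coordinate. It is \emph{admissible} if the following
conditions hold.
\begin{enumerate}
\item[(A1)] The field $k$ is totally real and $s \in X(k)$.
\item[(A2)] None of the numbers $j_m(s)$, $m \neq i$, is a singular modulus.
\item[(A3)] If one of these numbers is not integral at a finite place of $k$,
then no two of those which are integral there reduce to the $j$-invariants of
geometrically isogenous elliptic curves.
\end{enumerate}
Condition (A3) is empty when the $j_m(s)$ are algebraic integers. Our main
result is as follows (cf. Theorem~\ref{thm:height} and Theorem~\ref{thm:main}).

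\medskip
\begin{quotation}
Let $C$ be a free curve with an admissible asymptote in all directions but at
most one. Then only finitely many points of $C$ lie on a special subvariety of
codimension at least two.
\end{quotation}

\medskip\noindent
Habegger and Pila \cite{HP12} proved the conjecture for asymmetric curves,
which roughly means that the $j_m$ have different degrees. Daw and Orr
\cite{DO} proved it, using $G$-functions, when the closure of $C$ contains
$(\infty, \ldots, \infty)$. Further cases were obtained in \cite{Pa24} and
\cite{DOP}. Recently Papas \cite{Pa26} treated all curves in $Y(1)^3$, and two
relations with a common coordinate in $Y(1)^n$. Our result includes curves in
$Y(1)^n$, for any $n$, whose coordinates all have the same degree and have no
pole in common (Example~\ref{ex:curves}). It does not settle the conjecture
for arbitrary curves.

The proof uses no $G$-functions. Take a point of degree $D$ and of large height
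$h$ satisfying two modular relations, one of which has level $N$. Each
admissible asymptote is then very close to the point at some place, and the real
structure forces the isogenies at that place to be diagonal. At one asymptote
this gives $N \ll D^2 h$. At another it shows that $N$ is a product of two
integers of size $\sqrt{N}$. The Faltings height of the corresponding
intermediate elliptic curve then gives $h \ll \sqrt{N}$. Hence $h \ll D^2$.
The use of the Faltings height of isogenous curves in this problem is due to
Habegger \cite{Ha}. The use of Masser's transcendence measure near an
asymptote goes back to Andr\'e \cite{An}. The final counting argument is that of
Habegger and Pila \cite{HP12, HP16}.

\section{Preliminaries}

Throughout, $C$ is a free curve over $k$, and $X^{\circ} \subset X$ is the
complement of the poles of $j_1, \ldots, j_n$. Unless otherwise stated,
implied constants depend only on $C$ and $k$.

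\subsection{Heights and Weil functions}
Let $K$ be a number field. For a place $v$ of $K$, let $|\cdot|_v$ extend the
usual or the $p$-adic absolute value of $\QQ$. We set
$n_v = [K_v : \QQ_v]/[K:\QQ]$ and
$\lambda_v(\alpha) = \log \max\{1, |\alpha|_v\}$. Then, for $\alpha \in K$,
\begin{equation}
\label{eq:local:global}
h(\alpha) = \sum_v n_v \lambda_v(\alpha), \qquad
\lambda_v(\alpha) \leq [K:\QQ]\, h(\alpha).
\end{equation}
For $\xi \in X^{\circ}(\Qbar)$ we put
\[
D(\xi) = [k(\xi) : \QQ], \qquad h(\xi) = 1 + \max_m h(j_m(\xi)).
\]

An \emph{$M_k$-constant} is a family of numbers $c_v \geq 0$ which depend only
on the place of $k$ below $v$ and vanish for almost all places of $k$. For
$s \in X(k)$ we fix a non-negative Weil function $\ell_{s,v}$ of the divisor
$s$. We use the following standard facts (cf. \cite[Chapters~4 and 10]{La}).
\begin{enumerate}
\item[(W1)] Let $f \in k(X)^{\times}$ have order $r \neq 0$ at $s$. There is an
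$M_k$-constant such that $\ell_{s,v}(\xi) > c_v$ implies
\[
\tfrac{1}{2}\, \ell_{s,v}(\xi) \leq -\tfrac{1}{r} \log |f(\xi)|_v
\leq 2\, \ell_{s,v}(\xi).
\]
\item[(W2)] If $f, f' \in k(X)$ have no common pole, there is an $M_k$-constant
with $\min\{\lambda_v(f(\xi)), \lambda_v(f'(\xi))\} \leq c_v$.
\item[(W3)] We have $h(\xi) \ll 1 + \sum_v n_v \ell_{s,v}(\xi)$, and
$h(\xi) \ll 1 + h(j_m(\xi))$ for every $m$.
\end{enumerate}
The last one holds because a divisor of positive degree on $X$ is ample.

\subsection{Intermediate curves}

\begin{Lemma}
\label{lem:intermediate}
Let $\alpha, \beta \in \Qbar$ satisfy $\Phi_N(\alpha, \beta) = 0$, and assume
that they are not singular moduli. Then $N$ is the least degree of an isogeny
between the corresponding elliptic curves. For each positive divisor $e$ of $N$
there is a unique $\alpha_e \in \Qbar$ with
\[
\Phi_e(\alpha, \alpha_e) = \Phi_{N/e}(\alpha_e, \beta) = 0,
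\]
and $\alpha_e \in \QQ(\alpha, \beta)$.
\end{Lemma}

\begin{proof}
Let $\phi : E \to E'$ be a cyclic isogeny of degree $N$ with $j(E) = \alpha$
and $j(E') = \beta$. The group $\operatorname{Hom}(E,E')$ is free of rank one,
and $\phi$ generates it because its kernel is cyclic. This gives the first
assertion. Let $G_e$ be the subgroup of order $e$ of $\ker \phi$. Then
$j(E/G_e)$ satisfies the two equations. Conversely, any solution gives
isogenies $E \to E'' \to E'$ of degrees $e$ and $N/e$. Their composite is
$\pm\phi$, so that $E'' \simeq E/G_e$. By uniqueness, $\alpha_e$ is fixed by
$\operatorname{Gal}(\Qbar/\QQ(\alpha,\beta))$.
\end{proof}

\subsection{Isogenies at a finite place}
Up to sign, $\Phi_N \in \ZZ[X,Y]$ is monic in each variable. Hence, if
$\Phi_N(\alpha,\beta) = 0$, then $\alpha$ is integral at a finite place if and
only if $\beta$ is.

\begin{Lemma}
\label{lem:tate}
In the situation of Lemma~\ref{lem:intermediate}, let $v$ be a finite place
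with $\lambda_v(\alpha) > 0$. Then there are positive integers $a, d$ with
\[
N = ad, \qquad \lambda_v(\alpha_a) = a \lambda_v(\alpha) = d \lambda_v(\beta).
\]
\end{Lemma}

\begin{proof}
Over $\overline{K}_v$, the curve $E$ is a Tate curve
$\overline{K}_v^{\times}/q^{\ZZ}$ with $\lambda_v(\alpha) = -\log|q|_v$. The
roots of unity in $\ker\phi$ form a group $\mu_a$ with $a \mid N$, and
$E/\mu_a$ is the Tate curve with parameter $q^a$. The image of $\ker\phi$ in it
has order $d = N/a$ and contains no non-trivial root of unity. Its inverse image
in $\overline{K}_v^{\times}$ is therefore infinite cyclic, with a generator
$q'$ such that ${q'}^d = q^a$. Thus $E'$ is the Tate curve with parameter $q'$.
\end{proof}

\subsection{Isogenies at an infinite place}
Let $\HH$ be the upper half plane and $\FF$ the closure of the standard
fundamental domain of $\operatorname{SL}_2(\ZZ)$. For $\alpha \in \CC$ we set
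$y(\alpha) = \im\tau$, where $\tau \in \FF$ and $j(\tau) = \alpha$. Then
\begin{equation}
\label{eq:j:y}
\log\max\{1, |\alpha|\} = 2\pi y(\alpha) + O(1), \qquad
y(j(\tau)) \geq \im \tau \quad (\tau \in \HH).
\end{equation}
Recall that $\Phi_N(j(\tau), j(\tau')) = 0$ if and only if $\tau' = \gamma\tau$
for a primitive integral matrix $\gamma$ of determinant $N$.

Let $\rho(\tau)$ be the hyperbolic distance from $\ii$ to $\tau$, and let
$\Vert g \Vert$ be the largest absolute value of an entry of a matrix $g$. For
$g \in \operatorname{SL}_2(\RR)$, the sum of the squares of the entries is
$2\cosh\rho(g\ii)$. By the triangle inequality, any real matrix $g$ of positive
determinant satisfies
\begin{equation}
\label{eq:norm}
\Vert g \Vert^2 \ll \det(g)\, \exp\bigl(\rho(\tau) + \rho(g\tau)\bigr)
\qquad (\tau \in \HH).
\end{equation}

\begin{Lemma}
\label{lem:matrix}
Let $\tau, \tau' \in \FF$ have imaginary parts $y, y'$. Assume that
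$\tau' = \gamma\tau$, where
$\gamma = \left(\begin{smallmatrix} a & b \\ c & d \end{smallmatrix}\right)$
is integral of determinant $N$. Then $y' \leq Ny$ and
$\Vert\gamma\Vert \ll N$. If $c \neq 0$, then $yy' \leq N$.
\end{Lemma}

\begin{proof}
We have $y' = Ny/|c\tau + d|^2$ and $|c\tau + d| \geq \max\{1, |c|y\}$. This
gives the first and the last inequality. If $c \neq 0$, then \eqref{eq:norm}
gives $\Vert\gamma\Vert^2 \ll Nyy' \leq N^2$. If $c = 0$, then $ad = N$ and
$b = d\re\tau' - a\re\tau$, so that $\Vert\gamma\Vert \leq N$.
\end{proof}

\subsection{The Faltings height}
Let $h_{\rm Fal}(E)$ be the stable Faltings height of an elliptic curve $E$
over a number field $K$. By \cite[Proposition~1.1]{Si},
\begin{equation}
\label{eq:faltings}
12\, h_{\rm Fal}(E) = h(j(E)) - \frac{6}{[K:\QQ]}
\sum_{\sigma : K \to \CC} \log y(\sigma(j(E))) + O(1).
\end{equation}
The next lemma is well known. An explicit version is in \cite{Paz}.

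\begin{Lemma}
\label{lem:height:isogeny}
If $\alpha, \beta \in \Qbar$ and $\Phi_N(\alpha,\beta) = 0$, then
$|h(\alpha) - h(\beta)| \leq 12 \log N + O(1)$.
\end{Lemma}

\begin{proof}
An isogeny of degree $N$ changes $h_{\rm Fal}$ by at most $\frac{1}{2}\log N$
\cite[Lemma~5]{Fa}. It changes each logarithm in \eqref{eq:faltings} by at most
$\log N$, by Lemma~\ref{lem:matrix}.
\end{proof}

We also need the isogeny estimate of Masser and W\"ustholz \cite{MW}, in the
form of \cite[Th\'eor\`eme~1.4]{GR}. If two elliptic curves $E, E'$ over a
number field of degree $D$ are isogenous over $\Qbar$, then the least degree
$N$ of an isogeny between them satisfies
\begin{equation}
\label{eq:isogeny}
N \ll D^2 \bigl(1 + h(j(E)) + \log D\bigr)^2
\end{equation}
with an absolute implied constant. Here we have used \eqref{eq:faltings} to
replace $h_{\rm Fal}(E)$ by $h(j(E))$.

\subsection{Transcendence and counting}
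We quote three theorems.

\begin{Theorem}[{Masser \cite[Theorem~I]{Ma}}]
\label{thm:masser}
Let $\tau \in \HH$ be such that $j(\tau)$ is algebraic and not a singular
modulus. There is $c(\tau) > 0$ such that
$|\tau - \theta| \geq \exp(-c(\tau) (\log H)^4)$ whenever $H \geq 3$ and
$\theta$ is a root of a quadratic polynomial with integer coefficients of
absolute value at most $H$.
\end{Theorem}

\begin{Theorem}
\label{thm:ax}
Let $\tau_1, \ldots, \tau_n$ be holomorphic maps from an open disc in
$X(\CC)$ to $\HH$ with $j(\tau_m) = j_m$. Then they are algebraically
independent over $\CC$.
\end{Theorem}

Indeed, as $C$ is free, the Ax--Schanuel theorem of Pila and Tsimerman
\cite{PT} says that the $\tau_m$ and the $j_m$ together have transcendence
degree at least $n+1$, while the $j_m$ have transcendence degree one.

\begin{Theorem}[{Habegger--Pila \cite[Corollary~7.2]{HP16}}]
\label{thm:count}
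Let $W \subseteq \RR^a \times \RR^b$ be definable in $\RR_{\rm an,exp}$, and
let $\epsilon > 0$. There is $c(W,\epsilon)$ with the following property.
Assume that, for some $T \geq 1$, more than $c(W,\epsilon) T^{\epsilon}$ points
$x' \in \RR^b$ satisfy $(x,x') \in W$ for some $x \in \ZZ^a$ with coordinates of
absolute value at most $T$. Then there is a real analytic path $(0,1) \to W$
whose projection to $\RR^a$ is semi-algebraic and whose projection to $\RR^b$ is
not constant.
\end{Theorem}

\section{Heights and factorizations of the level}

The result of this section holds for every free curve.

\begin{Proposition}
\label{prop:factor}
Let $l \neq m$ and $\xi \in X^{\circ}(\Qbar)$. Assume that $\alpha = j_l(\xi)$
and $\beta = j_m(\xi)$ are not singular moduli and that
$\Phi_N(\alpha,\beta) = 0$. If $N = ee'$ with positive integers $e, e'$, then
\[
h(\xi) \ll \max\{e, e'\}.
\]
\end{Proposition}

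\begin{proof}
The assertion does not involve the ground field, so we may assume that all
poles of $j_l$ and $j_m$ are $k$-rational. Let $v$ run over the places of
$k(\xi)$. By Lemma~\ref{lem:intermediate}, this field contains $\alpha_a$ for
every $a \mid N$. By Lemma~\ref{lem:height:isogeny},
\begin{equation}
\label{eq:same:height}
h(\alpha_a) = h(\alpha) + O(\log 2N).
\end{equation}

\medskip
First we assume that $j_l$ and $j_m$ have no common pole. Put $\delta_v = 1$ if
$v$ is infinite and $\delta_v = 0$ otherwise. By Lemma~\ref{lem:tate},
Lemma~\ref{lem:matrix} and \eqref{eq:j:y},
\[
\lambda_v(\alpha_e) \ll e\,(\lambda_v(\alpha) + \delta_v), \qquad
\lambda_v(\alpha_e) \ll e'\,(\lambda_v(\beta) + \delta_v).
\]
Together with (W2) this gives
$\lambda_v(\alpha_e) \ll \max\{e,e'\}(c_v + \delta_v)$. Summing over $v$, we get
$h(\alpha_e) \ll \max\{e,e'\}$. Since $\max\{e,e'\} \geq \sqrt{N}$, the
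assertion follows from \eqref{eq:same:height} and (W3).

\medskip
Next we assume that $s$ is a common pole. We show that $h(\xi) \ll \sqrt{N}$.
Write $\ell_v = \ell_{s,v}(\xi)$. By (W1) we may choose an $M_k$-constant such
that
\[
\lambda_v(\alpha) \asymp \lambda_v(\beta) \asymp \ell_v
\qquad \text{whenever } \ell_v > c_v.
\]
We take $c_v$ large at the infinite places. Let $v$ be a place with
$\ell_v > c_v$.

If $v$ is finite, the integers of Lemma~\ref{lem:tate} satisfy
$a \asymp d \asymp \sqrt{N}$. Hence $\lambda_v(\alpha_a) \gg \sqrt{N}\,\ell_v$.

If $v$ is infinite, we embed $k(\xi)$ in $\CC$ accordingly. Write
$\alpha = j(\tau)$, $\beta = j(\tau')$ and $\tau' = \gamma\tau$ as in
Lemma~\ref{lem:matrix}. By \eqref{eq:j:y}, $y \asymp y' \asymp \ell_v$. If
$c \neq 0$, then $yy' \leq N$, so that $\ell_v \ll \sqrt{N}$. If $c = 0$, we may
take $a, d > 0$. Then $ad = N$ and $a/d = y'/y \asymp 1$. Moreover
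$\alpha_a = j(a\tau)$ by the uniqueness in Lemma~\ref{lem:intermediate}. Thus
again $\lambda_v(\alpha_a) \gg \sqrt{N}\,\ell_v$.

Therefore every place $v$ satisfies
\[
\ell_v \ll c_v + \delta_v \sqrt{N} +
\frac{1}{\sqrt{N}} \sum_{a \mid N} \lambda_v(\alpha_a).
\]
We sum over $v$ and use (W3) and \eqref{eq:same:height}. As $N$ has
$O(N^{1/4})$ divisors, we obtain
\[
h(\xi) \ll \sqrt{N} + N^{-1/4} h(\xi).
\]
This proves the assertion for large $N$. Each of the remaining values of $N$
accounts for only finitely many points $\xi$, because $C$ is free.
\end{proof}

\section{Isogenies near an admissible asymptote}

We begin with the lemma which makes isogenies diagonal.

\begin{Lemma}
\label{lem:diagonal}
Let $x \in \{0, 1/2\}$ and $y > 0$ be such that $j(x + \ii\, y)$ is algebraic
and not a singular modulus. There is $\kappa = \kappa(x,y) > 0$ with the
following property. Let
$g = \left(\begin{smallmatrix} a & b \\ c & d \end{smallmatrix}\right)$ be an
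integral matrix of positive determinant, $w \in \HH$, $w' = gw$ and
$H \geq \max\{3, \Vert g \Vert, |w'|\}$. If
\[
\max\{ |w - \ii\, y|,\ |\re w'| \} \leq \exp(-\kappa (\log H)^4),
\]
then $b = c = 0$ or $a = d = 0$.
\end{Lemma}

\begin{proof}
In this proof the constants depend on $x$ and $y$. Put
$\epsilon = \exp(-\kappa(\log H)^4)$ and $y' = \im w'$. In the equation
$cww' + dw' - aw - b = 0$, we replace $w$ by $\ii\, y$ and $w'$ by $\ii\, y'$.
This causes an error $O(H^2\epsilon)$. Taking real and imaginary parts, we get
\[
cyy' + b = O(H^2\epsilon), \qquad ay - dy' = O(H^2\epsilon).
\]
Hence
\begin{equation}
\label{eq:small}
ac\,y^2 + bd = cy\,(ay - dy') + d\,(cyy' + b) = O(H^3\epsilon).
\end{equation}

Suppose that $(ac, bd) \neq (0,0)$. If $ac$ and $bd$ are not non-zero integers
of opposite signs, then $|ac\,y^2 + bd| \geq \min\{1, y^2\}$. Otherwise we put
$r = -bd/(ac) > 0$ and $\theta = x + \ii\sqrt{r}$. Then $\theta$ is a root of
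the integral polynomial $4ac(T - x)^2 + 4bd$, whose coefficients are $O(H^2)$,
and
\[
|ac\,y^2 + bd| \geq y\,|y - \sqrt{r}| = y\,|(x + \ii\, y) - \theta|.
\]
By Theorem~\ref{thm:masser}, this is at least $\exp(-O((\log H)^4))$. In both
cases we contradict \eqref{eq:small} if $\kappa$ is large. Thus $ac = bd = 0$.
Since $ad - bc \neq 0$, the lemma follows.
\end{proof}

We will translate points of $\HH$ by rational numbers. This has little effect
on the level.

\begin{Lemma}
\label{lem:translate}
Let $R$ be a positive integer, $x, x' \in R^{-1}\ZZ$ and $w, w' \in \HH$. If
$\Phi_N(j(x + w), j(x' + w')) = 0$, then $w' = gw$ for a primitive integral
matrix $g$ such that $0 < \det g \leq R^4 N$ and $N$ divides $R^4 \det g$.
\end{Lemma}

\begin{proof}
Write $x' + w' = \gamma(x + w)$ with $\gamma$ primitive of determinant $N$. We
set
\[
U = \begin{pmatrix} R & -Rx' \\ 0 & R \end{pmatrix}, \qquad
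V = \begin{pmatrix} R & Rx \\ 0 & R \end{pmatrix},
\]
and $U\gamma V = tg$ with $g$ primitive and $t$ a positive integer. Then
$w' = gw$ and $t^2 \det g = R^4 N$. Multiplying by the adjugates of $U$ and $V$,
we see that $t$ divides the entries of $R^4\gamma$. Hence $t \mid R^4$, and
$R^4 \det g = (R^4/t)^2 N$.
\end{proof}

\begin{Proposition}
\label{prop:asymptote}
Let $s$ be an admissible asymptote in the direction $i$. Let $l, p, q$ be
indices different from $i$, with $p \neq q$. There is a constant $c_0$ with the
following property. Let $\xi \in X^{\circ}(\Qbar)$ satisfy
\[
\Phi_N(j_l(\xi), j_i(\xi)) = \Phi_M(j_p(\xi), j_q(\xi)) = 0,
\]
where none of these coordinates is a singular modulus. If
$h(\xi) \geq c_0 (\log 3NM)^4$, then the following hold.
\begin{enumerate}
\item[(1)] $M$ is a product of two positive integers which are $O(\sqrt{M})$.
\item[(2)] $N \ll D(\xi)^2 h(\xi)$.
\end{enumerate}
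\end{Proposition}

\begin{proof}
We write $D = D(\xi)$ and $h = h(\xi)$, and we take $c_0$ as large as the
argument requires. Note that $\log 3NM \ll h$.

\medskip
\emph{Step 1: a place at which $\xi$ is close to $s$.}
Let $S$ be the finite set of places of $k$ which are infinite or at which
$j_l(s)$ is not integral. We apply (W1) to $j_i$ and to $j_m - j_m(s)$ for
$m \neq i$. This gives an $M_k$-constant such that $\ell_{s,v}(\xi) > c_v$
implies
\begin{equation}
\label{eq:near}
|j_i(\xi)|_v > 1, \qquad |j_m(\xi) - j_m(s)|_v < 1 \quad (m \neq i).
\end{equation}
This is impossible if $v$ is not above $S$, for then $j_l(\xi)$ would be
integral at $v$ and $j_i(\xi)$ would not. Hence, by (W3), there is a place $v$
of $k(\xi)$ above $S$ with
\[
\ell_{s,v}(\xi) \gg h.
\]
In particular, \eqref{eq:near} holds at $v$, and $\lambda_v(j_i(\xi)) \gg h$.
Since $S$ is finite, we may let the constants depend on the place of $k$
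below $v$.

\medskip
\emph{Step 2: the case where $v$ is finite.}
Here $j_l(s)$ is not integral at $v$. By \eqref{eq:near}, the numbers $j_p(s)$
and $j_q(s)$ are both integral or both non-integral at $v$. In the first case
their reductions satisfy $\Phi_M = 0$, which contradicts (A3). Thus
$\lambda_v(j_m(\xi)) = \lambda_v(j_m(s)) \asymp 1$ for $m = l, p, q$.
Lemma~\ref{lem:tate}, applied to $j_p(\xi)$ and $j_q(\xi)$, now gives (1).

We apply the same lemma to $\alpha = j_l(\xi)$ and $\beta = j_i(\xi)$. We get
$N = ad$ with $a/d \gg h$ and $a \ll \lambda_v(\alpha_a)$. By
\eqref{eq:local:global} and Lemma~\ref{lem:height:isogeny}, we have
$\lambda_v(\alpha_a) \ll Dh$. Therefore $N = a^2/(a/d) \ll D^2 h$, which is (2).

\medskip
\emph{Step 3: proof of \textup{(1)} when $v$ is infinite.}
From now on $v$ is infinite, and we embed $k(\xi)$ in $\CC$ accordingly. By
(A1), $k$ is mapped into $\RR$. Let $z \in k(X)$ be a local parameter at $s$.
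Each $j_m$ is a Laurent series in $z$ with real coefficients. The point $\xi$
lies in a small disc around $s$, and $\zeta = z(\xi) \neq 0$ satisfies
$\log(1/|\zeta|) \gg h$.

Let $m \neq i$. As $j_m(s)$ is real, it equals $j(x_m + \ii\, y_m)$ for some
$x_m \in \{0, 1/2\}$ and $y_m > 0$. The function $y \mapsto j(x_m + \ii\, y)$ is
real-valued, and its derivative at $y_m$ is non-zero by (A2). Hence there is a
convergent power series $Y_m(z)$ with real coefficients such that
\[
Y_m(0) = y_m, \qquad j_m = j(x_m + \ii\, Y_m(z)).
\]
We put $w_m = \ii\, Y_m(\zeta)$, so that $w_m = \ii\, y_m + O(|\zeta|)$.

By Lemma~\ref{lem:translate} with $R = 2$, we have $w_q = gw_p$, where
$\det g \leq 16M$ and $M \mid 16\det g$. By \eqref{eq:norm},
$\Vert g \Vert \ll \sqrt{M}$. Since $h \geq c_0(\log 3NM)^4$,
Lemma~\ref{lem:diagonal} shows that $g$ is diagonal or anti-diagonal. Thus
$M \mid 16uu'$, where $u, u' \ll \sqrt{M}$ are the absolute values of the two
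non-zero entries of $g$. If $e = \gcd(M, 16u)$, then $M/e$ divides $u'$. This
proves (1).

\medskip
\emph{Step 4: the argument of $\zeta$.}
Put $\Psi = Y_q/Y_p$ if $g$ is diagonal, and $\Psi = Y_pY_q$ if $g$ is
anti-diagonal. The equation $w_q = gw_p$ shows that $\Psi(\zeta)$ is rational,
and in particular real. The series $\Psi$ has real coefficients. It is not
constant, by Theorem~\ref{thm:ax} applied on a disc near $s$. Let $r \geq 1$ be
the order of $\Psi - \Psi(0)$. There are only two choices for $\Psi$, so
$r \ll 1$. Then $\zeta^r(1 + O(|\zeta|))$ is real, and hence
\[
\arg \zeta \in \frac{\pi}{r}\ZZ + O(|\zeta|).
\]
The leading coefficient of $j_i$ is real, so the same holds for $\arg j_i(\xi)$.

Let $\tau \in \FF$ satisfy $j(\tau) = j_i(\xi)$. Since
$|j_i(\xi)| \gg |\zeta|^{-1}$, we have
$j_i(\xi) = \exp(-2\pi\ii\,\tau)(1 + O(|\zeta|))$. Therefore there is
$x \in (2r)^{-1}\ZZ$ such that $w' = \tau - x$ satisfies
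\[
\re w' = O(|\zeta|), \qquad h \ll \im w' \ll N.
\]
The upper bound for $\im w'$ comes from Lemma~\ref{lem:matrix}, because
$j_l(\xi)$ is bounded.

\medskip
\emph{Step 5: proof of \textup{(2)} when $v$ is infinite.}
By Lemma~\ref{lem:translate} with $R = 2r$, we have $w' = g'w_l$ with $g'$
primitive and $\det g' \asymp N$. By \eqref{eq:norm}, $\Vert g' \Vert \ll N$.
Lemma~\ref{lem:diagonal} applies again, so $g'$ is diagonal or anti-diagonal.
We put $w = w_l$ in the first case and $w = -1/w_l$ in the second. Then
\[
w' = \frac{a}{d}\, w
\]
with coprime positive integers $a, d$ such that $ad \asymp N$. Since
$\im w \asymp 1$, we have $a/d \gg h$.

The numbers $j(w) = j(w_l)$ and $j(w')$ are related to $j_l(\xi)$ and
$j_i(\xi)$ by isogenies of bounded degree. Hence they are not singular moduli,
and they generate a number field of degree $O(D)$. We have
\[
\Phi_{ad}(j(w), j(w')) = \Phi_a(j(w), j(aw)) = \Phi_d(j(aw), j(w')) = 0.
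\]
By Lemma~\ref{lem:intermediate}, $j(aw)$ belongs to that number field. By
Lemma~\ref{lem:height:isogeny}, its height is $O(h)$. Thus \eqref{eq:j:y} and
\eqref{eq:local:global} give
\[
a \ll \im(aw) \ll 1 + \log\max\{1, |j(aw)|\} \ll Dh.
\]
Therefore $N \ll ad = a^2/(a/d) \ll D^2 h$.
\end{proof}

\section{The height bound}

We say that two algebraic numbers are \emph{isogenous} if they satisfy
$\Phi_N = 0$ for some $N$.

\begin{Theorem}
\label{thm:height}
Let $C \subseteq Y(1)^n$ be a free curve with an admissible asymptote in all
directions but at most one. Let $\xi \in X^{\circ}(\Qbar)$. Assume that there
are two different pairs of indices such that the two coordinates of $\xi$ in
each pair are isogenous and are not singular moduli. Then
\[
h(\xi) \ll D(\xi)^2,
\]
and the levels of the two modular relations are $O(D(\xi)^6)$.
\end{Theorem}

\begin{proof}
We first choose indices. If the two pairs are disjoint, we call them $\{i,l\}$
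and $\{p,q\}$, in such a way that there are admissible asymptotes in the
directions $i$ and $p$. If they are not disjoint, three coordinates of $\xi$ are
pairwise isogenous. We then call their indices $i$, $p$ and $l = q$, again with
admissible asymptotes in the directions $i$ and $p$. In both cases
$i \notin \{p,q\}$, $p \notin \{i,l\}$, and
\[
\Phi_N(j_l(\xi), j_i(\xi)) = \Phi_M(j_p(\xi), j_q(\xi)) = 0
\]
for some $N$ and $M$.

Write $D = D(\xi)$ and $h = h(\xi)$. We may assume that $h \geq D^2$ and that
$h$ is larger than any given constant. By Lemma~\ref{lem:intermediate} and
\eqref{eq:isogeny}, $\log 3NM \ll \log h$. Hence
Proposition~\ref{prop:asymptote} applies at both asymptotes.

At the asymptote in the direction $i$, part (2) gives $N \ll D^2 h$. At the
asymptote in the direction $p$, the roles of the two relations are exchanged.
There part (1) shows that $N = ee'$ with $e, e' \ll \sqrt{N}$. By
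Proposition~\ref{prop:factor},
\[
h \ll \sqrt{N} \ll D\sqrt{h}.
\]
Thus $h \ll D^2$. The bound for the levels follows from \eqref{eq:isogeny}.
\end{proof}

\section{Finiteness}

Recall that the special subvarieties of $Y(1)^n$ are the irreducible components
of the loci defined by conditions of the form $\Phi_N(x_l, x_m) = 0$ with
$l \neq m$, and $x_m = \alpha$ with $\alpha$ a singular modulus.

\begin{Theorem}
\label{thm:main}
Let $C \subseteq Y(1)^n$ be a free curve with an admissible asymptote in all
directions but at most one. Then the intersection of $C$ with the union of all
special subvarieties of codimension at least two is finite.
\end{Theorem}

\begin{proof}
We fix an embedding $k \subset \CC$. Since $C$ is free, the points in question
are algebraic. We discard the singular points of $C$ and regard the others as
points of $X^{\circ}$. By Andr\'e's theorem \cite{An}, a plane curve which is
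not special contains only finitely many pairs of singular moduli. So we may also
discard the points with two singular moduli among their coordinates. Each
remaining point $\xi$ is of one of the following two types.
\begin{enumerate}
\item[(I)] There are different pairs $\{i,l\}$ and $\{p,q\}$ of isogenous
coordinates, none of which is a singular modulus.
\item[(II)] There is a pair $\{i,l\}$ of isogenous coordinates which are not
singular moduli, and a third coordinate $j_p(\xi)$ is a singular modulus. In
this case we put $q = p$.
\end{enumerate}
We fix the type and the indices, and write $D = D(\xi)$.

For type (I), Theorem~\ref{thm:height} gives $h(\xi) \ll D^2$, and the levels
are $O(D^6)$. For type (II), let $\Delta$ be the discriminant of $j_p(\xi)$. By
Siegel's lower bound for class numbers, $|\Delta| \ll D^3$. The number
$j_p(\xi)$ is an algebraic integer whose conjugates $\alpha$ satisfy
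$y(\alpha) \leq |\Delta|^{1/2}/2$. Hence $h(\xi) \ll |\Delta|^{1/2} \ll D^2$ by
(W3), and the level is $O(D^6)$ by \eqref{eq:isogeny}. By Northcott's theorem,
it is now enough to bound $D$.

Let $W$ be the set of
$(\gamma, \gamma', \tau) \in \operatorname{GL}_2^+(\RR)^2 \times \FF^n$ such that
\[
(j(\tau_1), \ldots, j(\tau_n)) \in C(\CC), \qquad
\gamma\tau_l = \tau_i, \qquad \gamma'\tau_p = \tau_q,
\]
and such that $\gamma'$ has trace zero in the case of type (II). The restriction
of $j$ to $\FF$ is definable in $\RR_{\rm an,exp}$ \cite{PS}, and hence so is
$W$.

The $D/[k:\QQ]$ conjugates of $\xi$ over $k$ give as many different points
$\tau \in \FF^n$. Each of them is the last component of a point of $W$ with
$\gamma, \gamma'$ integral and
$\Vert\gamma\Vert, \Vert\gamma'\Vert \ll D^6$. For a modular relation this
follows from Lemma~\ref{lem:matrix}. For type (II), $\tau_p$ is a root of an
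integral polynomial $aT^2 + bT + c$ of discriminant $\Delta$ with coefficients
$O(|\Delta|)$, and we take
$\gamma' = \left(\begin{smallmatrix} -b & -2c \\ 2a & b \end{smallmatrix}\right)$.

Suppose that $D$ is unbounded. Theorem~\ref{thm:count} with $\epsilon = 1/7$
gives a real analytic path $(\gamma(t), \gamma'(t), \tau(t))$ in $W$ such that
$(\gamma(t), \gamma'(t))$ is semi-algebraic and $\tau(t)$ is not constant. The
entries of $\gamma(t)$ and $\gamma'(t)$ generate a field $L$ of transcendence
degree at most one over $\CC$. The two equations defining $W$ show that two of
the functions $\tau_1(t), \ldots, \tau_n(t)$ are algebraic over the field
generated by $L$ and the other $n-2$. For type (II) we use here that a real
matrix of trace zero and positive determinant has non-zero lower left entry.
Thus
\[
P(\tau_1(t), \ldots, \tau_n(t)) = 0
\]
for some non-zero polynomial $P$ over $\CC$.

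The image of the path in $C(\CC)$ is not constant. So it passes through a smooth
point at which no coordinate is $0$ or $1728$. On a disc around this point, the
$\tau_m(t)$ extend to holomorphic functions $\tau_m$ with $j(\tau_m) = j_m$. The
function $P(\tau_1, \ldots, \tau_n)$ vanishes along a non-constant arc, and hence
on the whole disc. This contradicts Theorem~\ref{thm:ax}.
\end{proof}

\begin{Example}
\label{ex:curves}
Let $Z$ be any smooth projective geometrically irreducible curve over $\QQ$, of
genus $g$, with distinct rational points $s_1, \ldots, s_n$. Choose
$f_m \in \QQ(Z)$ with polar divisor $(2g+1)s_m$. There are only finitely many
rational singular moduli. So, after replacing $f_m$ by $Af_m + B$ with suitable
integers $A \neq 0$ and $B$, all values $f_m(s_i)$ with $i \neq m$ are integers
and none is a singular modulus. Let $C$ be the image of
$Z \setminus \{s_1, \ldots, s_n\}$ under $(f_1, \ldots, f_n)$. It is free,
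because two functions satisfying a modular relation have the same poles. The
points $s_i$ give admissible asymptotes in all directions, so
Theorem~\ref{thm:main} applies. All coordinates of $C$ have the same degree, and
no two of them have a common pole.
\end{Example}

\begin{Remark}
The hypothesis on the asymptotes enters only through
Proposition~\ref{prop:asymptote}. At a complex place of $k$, the
two real equations in the proof of Lemma~\ref{lem:diagonal} involve four real
parameters of the limit curves, and they no longer reduce to an equation in one
of them. We do not know how to treat this case.
\end{Remark}

\end{document}
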